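\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\vp}{\varepsilon}
\newcommand{\ovl}{\overline}
\DeclareM‌athOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}

\begin{document}

\begin{center}
{\bf SMOOTH EXHAUSTIONS OF $\C$-CONVEX DOMAINS\\ AND LEMPERT'S THEOREM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.25in}

\centerline{1. INTRODUCTION}

In this note we prove that a bounded $\C$-convex domain, with no assumption on
its boundary, is an increasing union of smooth strongly $\C$-convex domains,
and that Lempert's theorem holds on all $\C$-convex domains. A domain in
$\C^n$ is $\C$-convex if its nonempty intersections with complex lines are
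connected and simply connected. Lempert showed that the Carath\'eodory and
Kobayashi distances agree on convex domains ([\ref{L1}]) and on smooth strongly
$\C$-convex domains ([\ref{L2}]). Whether this remains true on every bounded
$\C$-convex domain, and whether every such domain can be exhausted by smooth
ones, are questions from Znamenskii's list [\ref{Z}]; see also [\ref{APS}],
section~2.5, and [\ref{NPZ}]. They do not reduce to the convex case: the
symmetrized bidisc is $\C$-convex ([\ref{NPZ}]), but has no exhaustion by
domains biholomorphic to convex ones ([\ref{E}]). The best general result known
to us is due to Jacquet, who answered both questions when the boundary is $C^2$
([\ref{J}]). Some nonsmooth domains have been treated by explicit computation.
For instance, the symmetrized bidisc has a smooth exhaustion ([\ref{PZ}]), and
Lempert's theorem holds on the tetrablock ([\ref{EKZ}]).

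The natural candidates for an exhaustion are the interior level sets of the
boundary distance, and Jacquet's proof is based on this function. We take two
ideas from Straube's study [\ref{St}] of these level sets in the
$\bar\partial$-Neumann problem. The first is to estimate mixed second
derivatives by applying Cauchy-Schwarz to a positive semi-definite form that
agrees with the Hessian in complex tangential directions. The second, which
rests on a formula of Weinstock ([\ref{W}]), is that an inward parallel
displacement increases the second fundamental form by a multiple of its square,
and so controls the mixed terms as well. Together they show that smoothing a
suitable $C^1$ hypersurface at scale $\sigma$ violates $\C$-convexity only by
$O(\sigma)$, and that a displacement by $O(\sigma)$ repairs this. We obtain the
exhaustion in this way in section~2 (Theorem~\ref{thm1}). The hypersurface
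that is needed lies in the dual space. It is constructed in sections~3 and~4
from an extremal problem for analytic discs. Lempert's theorem is deduced in
section~5 (Theorem~\ref{thm2}).

General references are [\ref{APS}] and [\ref{H}] for $\C$-convexity, and
[\ref{JP}] for invariant distances.
\bigskip

\goodbreak
\centerline{2. DOMAINS WITH STRONGLY $\C$-CONVEX EXHAUSTIONS}

We write $H_\rho$ for the real Hessian of a function $\rho$, and do not
distinguish between a real symmetric form and its matrix. A bounded domain in
$\C^n$, $n\ge 2$, with $C^\infty$ boundary and defining function $\rho$ is
\emph{strongly $\C$-convex} (or strongly linearly convex) if $H_\rho(w,w)>0$
for all nonzero complex tangent vectors $w$ to the boundary. The open unit ball
of $\C^n$ is $\B$, and $\Delta$ is the unit disc.

\begin{thm}\label{thm1}
Let $\Omega\subset\C^n$, $n\ge2$, be a $\C$-convex domain that contains no
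complex line (for example, a bounded one). Then there are strongly $\C$-convex
domains $D_1\Subset D_2\Subset\cdots$ with real analytic boundaries whose union
is $\Omega$.
\end{thm}

\begin{rem}\label{rem1}
An increasing union of $\C$-convex domains is $\C$-convex. So among bounded
domains, the existence of such an exhaustion characterizes the $\C$-convex
ones.
\end{rem}

\begin{rem}\label{rem2}
When $b\Omega$ is rough, the level sets of the distance to $b\Omega$ may have
corners. In contrast to the convex and the pseudoconvex case, corners cannot
simply be rounded off, because an intersection of $\C$-convex domains need not
be $\C$-convex. This is why we use the distance to an auxiliary hypersurface.
\end{rem}

Set $z\cdot x=\sum z_jx_j$ and $\ell_z(x)=1-z\cdot x$. The dual complement of
$E\subset\C^n$ is
\[
E^*=\{z\in\C^n:\ell_z(x)\ne0\text{ for all }x\in E\}.
\]
We use two standard facts (see [\ref{APS}], sections~2.3 and~2.5, and
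[\ref{H}], section~4.6; for the duality in (b), see also [\ref{Ba}]).
\begin{enumerate}
\item[(a)] If $\Omega$ is a $\C$-convex domain containing $0$, then
$\Omega^{**}=\Omega$, and the planar domain $z\cdot\Omega$ is simply connected
for every $z\neq0$.
\item[(b)] A strongly $\C$-convex domain $W$ is $\C$-convex. If $0\in W$, then
$(\ovl W)^*$ is again a strongly $\C$-convex domain.
\end{enumerate}
After an affine change of coordinates, $\ovl\B\subset\Omega$. Then $\Omega^*$
is a compact subset of $\B$. It is connected: its intersection with a line
$\C z$ contains $0$, and corresponds under inversion to the complement of
$z\cdot\Omega$ in the Riemann sphere. It also spans $\C^n$. Indeed, if
$z\cdot x=0$ for all $z\in\Omega^*$, then $\Omega=\Omega^{**}$ is invariant
under translation by $\C x$.

Theorem~\ref{thm1} will follow from the existence of a function with the
properties listed next. We postpone its construction to sections~3 and~4.

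\begin{prop}\label{prop1}
Let $\Omega\supset\ovl\B$ be as in Theorem~\ref{thm1}. There is a continuous
function $G:\B\to(0,1]$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $G=1$ on $\Omega^*$. For each compact $T\subset\Omega$ there is
$\theta_T<1$ such that $\{G\ge\theta_T\}\subset T^*$.
\item[\rm(ii)] On $V:=\{G<1\}$ the function $G$ is $C^1$, and
$\xi:=2(\partial G/\partial z_1,\dots,\partial G/\partial z_n)$ does not
vanish.
\item[\rm(iii)] There are symmetric complex bilinear forms $B_z$, continuous in
$z\in V$, with $B_z(v,v)=0$ whenever $\xi(z)\cdot v=0$, for which the following
holds. For each compact subset of $V$ there is a constant $A$ such that the
distance from
\[
\frac{\xi(z)-\xi(z+tv)}{t}\cdot v+B_z(v,v)
\]
to the sector $\Sigma_A:=\{\lambda\in\C:|\lambda|\le A\re\lambda\}$ tends to
$0$ as $t\to0^+$, uniformly for $z$ in that subset and $|v|=1$.
\end{enumerate}
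\end{prop}

Fix a compact set $T\subset\Omega$ that contains a neighborhood of $\ovl\B$, so
that $T^*\Subset\B$. It suffices to find a strongly $\C$-convex domain $W$ with
\begin{equation}\label{goal}
\Omega^*\subset W\subset\ovl W\subset T^*.
\end{equation}
For then $D:=(\ovl W)^*$ is strongly $\C$-convex by (b), it contains $T$, and
its closure lies in the compact set $W^*\subset\Omega^{**}=\Omega$. A
$C^2$-small perturbation makes $bD$ real analytic and preserves these
properties.

Choose $\theta\in(\theta_T,1)$ and put $u=\theta-G$. The zero set of $u$ is a
compact $C^1$ hypersurface in $V$. The estimates below take place on a small
fixed neighborhood of it, and constants $C$ are independent of $\sigma$. Let
$\chi\ge0$ be a smooth, radial, radially nonincreasing function with support in
$\B$ and integral one. Let $\chi_\sigma(y)=\sigma^{-2n}\chi(y/\sigma)$, and
denote by $u^\sigma$, $\xi^\sigma$, $B^\sigma$ the convolutions of $u$, $\xi$,
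$B$ with $\chi_\sigma$. Since $\xi$ is continuous and zero-free,
\begin{equation}\label{size}
|\nabla u^\sigma|\ge1/C,\qquad \|H_{u^\sigma}\|=o(1/\sigma)\quad
\text{as }\sigma\to0^+.
\end{equation}

Consider the real symmetric form
\[
Q^\sigma(v,w):=H_{u^\sigma}(v,w)+\re B^\sigma(v,w)
=\re\big(-(\nabla_v\xi^\sigma)\cdot w+B^\sigma(v,w)\big),
\]
where $\nabla_v$ is the real directional derivative. The sector $\Sigma_A$ is
closed and convex. Convolving the expression in (iii) with $\chi_\sigma$ and
letting $t\to0^+$ therefore gives
$-(\nabla_v\xi^\sigma)\cdot v+B^\sigma(v,v)\in\Sigma_A$. The real part of this
number is $Q^\sigma(v,v)$ and its imaginary part is $-Q^\sigma(v,iv)$. Thus
$Q^\sigma$ is positive semi-definite, and
$q(\alpha):=Q^\sigma(e^{i\alpha}v,e^{i\alpha}v)$ satisfies $|q'|\le2Aq$. In
particular,
\begin{equation}\label{rot}
0\le Q^\sigma(iv,iv)\le e^{\pi A}Q^\sigma(v,v).
\end{equation}

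We now use this positivity to bound mixed derivatives, in the manner of
[\ref{St}], (7). For unit vectors $v,w$, the real and imaginary parts of
$\nabla_w(\xi^\sigma\cdot v)$ are $-Q^\sigma(w,v)$ and $Q^\sigma(w,iv)$, up to
bounded terms. By Cauchy-Schwarz and (\ref{rot}),
\begin{equation}\label{CS}
|\nabla(\xi^\sigma\cdot v)|\le C+C\,Q^\sigma(v,v)^{1/2}(\tr Q^\sigma)^{1/2},
\qquad |v|=1.
\end{equation}
We also have the Poincar\'e inequality
\begin{equation}\label{Poin}
\int|f(y)-(f*\chi_\sigma)(z)|\,\chi_\sigma(z-y)\,dy
\le C\sigma\,(|\nabla f|*\chi_\sigma)(z).
\end{equation}
(Scale to $\sigma=1$ and $z=0$. The left side is at most
$C\iint|f(x)-f(y)|\min\{\chi(x),\chi(y)\}\,dx\,dy$. Now apply the usual
inequality on each ball $\{\chi>s\}$, and integrate in $s$.)

Fix a point $z$ and a unit vector $v$ with $\xi^\sigma(z)\cdot v=0$. Apply
(\ref{Poin}) to $f=\xi^\vp\cdot v$, insert (\ref{CS}) with $\vp$ in place of
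$\sigma$, and use Cauchy-Schwarz in the integral. As $\vp\to0$, we have
$Q^\vp*\chi_\sigma=Q^\sigma*\chi_\vp\to Q^\sigma$. Since
$\tr Q^\sigma\le C/\sigma$, the result at $z$ is
\[
|\xi\cdot v|*\chi_\sigma\le C\sigma+C\sigma^{1/2}Q^\sigma(v,v)^{1/2}.
\]
The quadratic form $B_y$ vanishes on the kernel of $\xi(y)$, so
$|B_y(v,v)|\le C|\xi(y)\cdot v|$. Hence
$|B^\sigma(v,v)|\le C\sigma+Q^\sigma(v,v)$ at $z$. By the definition of
$Q^\sigma$, this gives
\begin{equation}\label{defect}
H_{u^\sigma}(v,v)\ge-C\sigma\qquad\text{if }|v|=1,\ \xi^\sigma\cdot v=0.
\end{equation}

It remains to remove the error in (\ref{defect}). For small $\sigma$, the open
set $W_\sigma:=\{G>\theta_T\}\cap\{u^\sigma<0\}$ is smoothly bounded, is
relatively compact in $\{G>\theta_T\}$, and contains a fixed neighborhood of
$\Omega^*$. By (\ref{size}) and Taylor's formula, $bW_\sigma$ has interior and
exterior tangent balls of a radius $r_\sigma$ with
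$r_\sigma/\sigma\to\infty$. The signed distance $d$ to $bW_\sigma$ (negative
inside) is thus smooth where $|d|<r_\sigma$. For $p\in bW_\sigma$, let $\nu$ be
the outward unit normal and $H=H_d(p)$. Then $\|H\|\le1/r_\sigma$, and by
(\ref{defect}) there is a constant $C_1>0$ with $H(v,v)\ge-C_1\sigma|v|^2$ for
complex tangent vectors $v$ at $p$. Set
\[
\tau=2C_1\sigma,\qquad \rho(z)=d(z)+\tau(12+|z|^2).
\]

A zero of $\rho$ has the form $z=p-s\nu$ with $12\tau\le s\le13\tau$, and
$s/r_\sigma\le1/2$ if $\sigma$ is small. At $z$, the gradient of $d$ is $\nu$
and its Hessian is $H_s:=H({\bf1}-sH)^{-1}$ ([\ref{W}]; see [\ref{St}],
Remarks~1 and~3). Consequently,
\begin{equation}\label{Ric}
H_s-H=s({\bf1}-sH)H_s^2\ge\frac s2H_s^2,\qquad \|H_s\|\le\frac1s.
\end{equation}
The gradient of $\rho$ at $z$ is $\nu+2\tau z\ne0$. Let $w$ be a unit complex
tangent vector to $\{\rho=0\}$ at $z$, and let $v$ be its orthogonal projection
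to the complex tangent space of $bW_\sigma$ at $p$. Then $|w-v|\le2\tau$, and
the square in (\ref{Ric}) absorbs the mixed term:
\begin{align*}
H_\rho(w,w)&=H_s(v,v)+2H_s(v,w-v)+H_s(w-v,w-v)+2\tau\\
&\ge-C_1\sigma+\frac s2|H_sv|^2-4\tau|H_sv|-\frac{4\tau^2}s+2\tau\\
&\ge-\frac\tau2-\frac{12\tau^2}s+2\tau\ \ge\ \frac\tau2.
\end{align*}
For small $\sigma$, the connected set $\Omega^*$ lies in one component $W$ of
$\{\rho<0\}$. This component is strongly $\C$-convex and satisfies
(\ref{goal}). Theorem~\ref{thm1} is thereby reduced to
Proposition~\ref{prop1}.
\bigskip

\goodbreak
\centerline{3. DISCS IN A FAMILY OF COMPLEX LINES}

Let $S=\{\zeta\in\C:0<\re\zeta<1\}$, and let $\widehat S$ be its closure
together with the two points $\pm i\infty$. A conformal map identifies
$\widehat S$ with $\ovl\Delta$, and $b\widehat S:=\widehat S\setminus S$ with
the unit circle. Let $L=i\mathbb R\cup\{\pm i\infty\}$ be the closed left side,
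and let $I\subset L$ be the segment $[-i,i]$. Call a continuous map
$\phi:\widehat S\to\C^n$, holomorphic on $S$, \emph{admissible} if
\[
\phi(b\widehat S)\subset\Omega,\qquad \phi(L)\subset\B.
\]
For $0\ne z\in\Omega^*$, the boundary values of $z\cdot\phi$ lie in the simply
connected domain $z\cdot\Omega$, so all its values do. By (a), it follows that
$\phi(\widehat S)\subset\Omega$.

If $g:z\cdot\Omega\to\Delta$ is conformal and $k<1$ is the maximum of $|g|$ on
$z\cdot\ovl\B$, the three lines theorem gives
$|g(z\cdot\phi(\zeta))|\le k^{1-\re\zeta}$. Because $\Omega^*$ spans $\C^n$,
admissible maps are uniformly bounded on each strip $\{0\le\re\zeta\le\theta\}$
with $\theta<1$. Their closure $\mathcal F$ under locally uniform convergence
on $S$ is therefore compact. It is invariant under vertical translations of
$S$. Fix $c_0\in(0,1/4)$ such that $|\phi|^2\le1/(2c_0)$ for $\re\zeta\le1/2$
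and all $\phi\in\mathcal F$. By the maximum principle,
\begin{equation}\label{left}
|\phi(\zeta)|^2\le1+c_0^{-1}\re\zeta,\qquad
0<\re\zeta\le1/2,\quad\phi\in\mathcal F.
\end{equation}

For $z\in\B$ define
\begin{equation}\label{G}
G(z)=\inf\{\re\zeta:\zeta\in S,\ \ell_z(\phi(\zeta))=0
\text{ for some }\phi\in\mathcal F\},
\end{equation}
with $G(z)=1$ if there is no such $\zeta$. By (\ref{left}), all the functions
$\ell_z\circ\phi$ have positive real part on a strip $\{0<\re\zeta<t_0\}$,
where $t_0>0$ is locally independent of $z$. So $G>0$, and none of these
functions vanishes identically. Hurwitz's theorem now shows that $G$ is upper
semicontinuous, and that $G=1$ on $\Omega^*$. Compactness and translation
invariance of $\mathcal F$ show that $G$ is lower semicontinuous, and that if
$G(z)<1$, there is $\phi\in\mathcal F$ with $\ell_z(\phi(G(z)))=0$. We call
such a map \emph{extremal} for $z$.

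Given $x\in\Omega$, choose a polynomial path $[0,1]\to\Omega$ from $0$ to $x$.
It maps a thin closed ellipse around $[0,1]$ into $\Omega$, and an arc of the
boundary of the ellipse into $\B$. After a conformal reparametrization, it is
an admissible map that takes the value $x$ in $S$. Adding small constants keeps
it admissible. Hence for compact $T\subset\Omega$ there is $\theta_T<1$ such
that each point of $T$ is the value of an admissible map at a point with
$\re\zeta<\theta_T$. This proves part (i) of Proposition~\ref{prop1}.

For the other two parts we need a substitute for convex combinations of
admissible maps. It comes from the following theorem on the nonlinear
Riemann-Hilbert problem, due to Shnirelman and Forstneri\v c ([\ref{Sh}];
[\ref{F}], Theorem~1; see also [\ref{We}], chapter~2). We state it on
$\widehat S$.

\smallskip
\noindent(RH) {\em Let $\Gamma_\zeta$, $\zeta\in b\widehat S$, be a smooth
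family of smooth Jordan curves in $\C$, each surrounding $0$. The zero-free
continuous functions $f$ on $\widehat S$ that are holomorphic on $S$ and
satisfy $f(\zeta)\in\Gamma_\zeta$ on $b\widehat S$ form a family $f_s$
parametrized by a circle, with $f_s(\zeta)$ jointly continuous. The map
$s\mapsto f_s(\zeta)$ is injective for every $\zeta\in\widehat S$, and its
image is $\Gamma_\zeta$ when $\zeta\in b\widehat S$.}
\smallskip

Let $\phi_0,\phi_1$ be admissible, and put $\psi=\phi_1-\phi_0$. For
$\zeta\in b\widehat S$, let $X_\zeta$ be the set of $\lambda\in\C$ for which
$\phi_0(\zeta)+\lambda\psi(\zeta)$ lies in $\B$ if $\zeta\in L$, and in
$\Omega$ otherwise. Because $\Omega$ is $\C$-convex, each $X_\zeta$ is a simply
connected domain containing $0$ and $1$. The set
$\{(\zeta,\lambda):\lambda\in X_\zeta\}$ is open in $b\widehat S\times\C$.
There is a smooth family of smoothly bounded Jordan domains $E_\zeta$ with
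\begin{equation}\label{family}
\{0,1\}\subset E_\zeta\Subset X_\zeta,\qquad\zeta\in b\widehat S.
\end{equation}
To construct it, divide $b\widehat S$ into finitely many closed arcs, on each
of which a single domain satisfies (\ref{family}). At a common endpoint of two
arcs, choose a third domain that satisfies (\ref{family}) and contains the
closures of both. It satisfies (\ref{family}) on a short interval around that
endpoint. Within this interval, expand the first domain to the third, and then
shrink the third to the second.

Over $[-2i,2i]$, each $X_\zeta$ is a round disc or the plane. We may therefore
require that all $E_\zeta$ with $\zeta\in I$ be round discs. Alternatively, we
may require that they all equal one thin ellipse with foci $0$ and $1$. Each
choice yields one of the next two lemmas. In both we use the following
consequence of the reflection principle and Schottky's theorem.

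\smallskip
\noindent(Sch) {\em The functions that are continuous on $\widehat S$, are
holomorphic on $S$, omit $0$ and $1$, and map $I$ into $(0,1)$ extend to a
locally uniformly bounded family of holomorphic functions on
$S\cup(-i,i)\cup(-S)$.}

\begin{lem}\label{lem1}
Let $\phi_0,\phi_1$ be admissible. There are functions $h_t$, $0\le t\le1$,
jointly continuous on $[0,1]\times\widehat S$, such that $h_0\equiv0$,
$h_1\equiv1$, $h_t(0)=t$, and $\phi_0+h_t(\phi_1-\phi_0)$ is admissible. For
$0<t<1$, $h_t$ belongs to the family in {\rm(Sch)}.
\end{lem}

\begin{proof}
Take $E_\zeta$ equal to the ellipse on $I$. Let
$g_\zeta:\Delta\to E_\zeta$ be conformal with $g_\zeta(0)=0$ and
$r_\zeta:=g_\zeta^{-1}(1)>0$, and put $R_\zeta(\mu)=g_\zeta(r_\zeta\mu)$. These
maps depend smoothly on $\zeta$ (as the Green functions do), fix $0$ and $1$,
and are univalent on a common neighborhood of $\ovl\Delta$. In that
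neighborhood, choose a smooth Jordan curve $\Gamma$ that contains $[0,1]$ and
has inner normal $i$ at $0$. The curves
$\Gamma_\zeta=R_\zeta(\Gamma)\subset X_\zeta$ pass through $0$ and $1$. For
$\zeta\in I$ they coincide and, by symmetry, contain $[0,1]$.

The inner normal to $\Gamma_\zeta$ at $0$ is $iR_\zeta'(0)$. Its winding number
on $b\widehat S$ is zero, in view of the homotopy $R_\zeta(\mu)/\mu$,
$0\le\mu\le1$. Choose a polynomial $p$ in the disc variable with
$|\im p-\arg(iR'_\zeta(0))|<1$ on $b\widehat S$. For small $\vp>0$, the point
$\vp e^{p(\zeta)}$ lies inside $\Gamma_\zeta$. So (RH) applies to the curves
$\Gamma_\zeta-\vp e^{p(\zeta)}$, and $-\vp e^p$ and $1-\vp e^p$ are among the
zero-free solutions. Adding $\vp e^p$ back, we get a circle of functions with
disjoint graphs and boundary values on $\Gamma_\zeta$, two of which are the
constants $0$ and $1$. Let $h_t$ be the one with $h_t(0)=t$. For $0<t<1$ it
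omits $0$ and $1$, so on $I$ it cannot leave the arc $(0,1)$.
\end{proof}

\begin{lem}\label{lem2}
For each $\theta\in(0,1)$ there is $c>0$ with the following property. Given
$\phi_0,\phi_1\in\mathcal F$, there is $\lambda_0\in\C$ with
$|\lambda_0|\le1/c$ such that
\begin{equation}\label{fat}
\ell_y\big((1-\lambda)\phi_0(\zeta)+\lambda\phi_1(\zeta)\big)\ne0
\end{equation}
whenever $y\in\B$, $|\lambda-\lambda_0|<c$, $|\zeta-\theta|<c$, and
$\re\zeta<G(y)$.
\end{lem}

\begin{proof}
We may assume that $\phi_0,\phi_1$ are admissible. The general case follows by
passing to a limit and using Hurwitz's theorem in the variable $y$. Take
$E_\zeta$ round on $I$, and apply (RH) to $\Gamma_\zeta=bE_\zeta$. For
$\zeta\in S$, let $E_\zeta$ be the domain bounded by the Jordan curve
$s\mapsto f_s(\zeta)$.

For $\zeta\in b\widehat S$, the function $\log(1-1/\lambda)$ has a branch
outside $E_\zeta$ that vanishes at $\infty$ and depends continuously on
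$\zeta$. So $f_s-1$ has the same winding number on $b\widehat S$ as $f_s$, and
$f_s$ omits $1$ as well as $0$. The winding numbers of $s\mapsto f_s(\zeta)$
about $0$ and $1$ are then independent of $\zeta$. Hence $0,1\in E_\zeta$ for
all $\zeta\in\widehat S$.

The maps $\phi_0+f_s\psi$ are admissible. If $\re\zeta<G(y)$, the loop
$s\mapsto\ell_y(\phi_0(\zeta)+f_s(\zeta)\psi(\zeta))$ therefore avoids $0$.
Moving $\zeta$ horizontally to $L$ deforms it, within $\C\setminus\{0\}$, to a
loop in the right half-plane. By the argument principle, (\ref{fat}) holds for
all $\lambda\in E_\zeta$. So we only need a disc of controlled size and
position in $E_\zeta$.

For $s_1,\dots,s_4$ in cyclic order, the cross ratio
\[
\frac{(f_{s_1}-f_{s_2})(f_{s_3}-f_{s_4})}{(f_{s_1}-f_{s_3})(f_{s_2}-f_{s_4})}
\]
omits $0$ and $1$. It maps $I$ into $(0,1)$, because there the four points lie
on a circle. By (Sch), its modulus at $\theta$ has a bound depending only on
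$\theta$. By Ahlfors' theorem ([\ref{A}]), a Jordan curve with such a bound on
these cross ratios is the image of a circle under a $K$-quasiconformal
homeomorphism $\Phi$ of the sphere, where $K$ depends only on the bound. After
precomposing with a M\"obius map, $\Phi$ fixes $0,1,\infty$. Then
$\Phi^{-1}(E_\theta)$ is a round disc containing $0$ and $1$, so it contains a
disc of radius $1/2$ lying in $\Delta$. The normalized $K$-quasiconformal maps
form a compact family of homeomorphisms. Thus $E_\theta$ contains a disc
$\{|\lambda-\lambda_0|<2c_1\}$ with $|\lambda_0|\le1/c_1$, where $c_1>0$
depends only on $\theta$.

Finally, the holomorphic functions on $S$ that omit $0$ and $1$ are
equicontinuous in the spherical metric. So there is $c\in(0,c_1)$, depending
only on $\theta$, such that $bE_\zeta$ misses $\{|\lambda-\lambda_0|<c_1\}$ for
$|\zeta-\theta|<c$. By continuity of winding numbers, this disc remains in
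$E_\zeta$.
\end{proof}

\begin{rem}\label{rem3}
The relation between hulls fibered over the circle and quasicircles is due to
S\l odkowski ([\ref{Sl}]). Hulls with smooth strictly $\C$-convex fibers were
studied by Whittlesey ([\ref{Wh}]). Here the Riemann-Hilbert problem is solved
only in the lines joining two given discs. That problem is scalar, and the
slices can be exhausted by smooth domains whatever $b\Omega$ looks like.
\end{rem}
\medskip

\goodbreak
\centerline{4. REGULARITY OF THE EXTREMAL FUNCTION}

We prove parts (ii) and (iii) of Proposition~\ref{prop1}. The first step is to
show that an admissible map loses a definite amount in (\ref{G}) if it stays
away from the unit sphere on $L$. For admissible $\phi$, let $p_\phi$ be the
bounded harmonic function on $S$ with boundary values $1-|\phi|^2$ on the left
side and $0$ on the right side. We claim that for $z\in\B$ and $\zeta_0\in S$,
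\begin{equation}\label{gain}
\ell_z(\phi(\zeta_0))=0\quad\Longrightarrow\quad
G(z)\le\re\zeta_0-c_0\,p_\phi(\zeta_0).
\end{equation}

Let $b$ be smooth and compactly supported on $i\mathbb R$, with
$0\le b\le1-|\phi|^2-\vp_0$ for some $\vp_0>0$. Let $\Pi$ be holomorphic on $S$
and continuous on $\widehat S$, with real part $b$ on the left side and $0$ on
the right side. Put $\Theta(\zeta)=\zeta-c_0\Pi(\zeta)$. The maximum principle
and the choice of $c_0$ give
\begin{equation}\label{left2}
|\phi(\zeta)|^2\le1-\vp_0+c_0^{-1}\re\Theta(\zeta),\qquad0\le\re\zeta\le1/2.
\end{equation}
Since $\re\Pi\le1$, this applies in particular wherever $\re\Theta\le1/4$. We
have $\re\Theta\le0$ on the left side and $\re\Theta=1$ on the right side, and
$\Theta(\zeta)-\zeta$ is bounded. By the argument principle on tall rectangles,
$\Theta$ takes each value in $S$ exactly once. So there is a holomorphic
inverse $\Theta^{-1}:S\to S$, at bounded distance from the identity. By
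(\ref{left2}), the map
\[
\zeta\mapsto\phi\big(\Theta^{-1}(\vp+(1-2\vp)\zeta)\big)
\]
is admissible for $0<\vp<c_0\vp_0$. As $|\phi(\zeta_0)|>1$, (\ref{left2}) also
shows that $\Theta(\zeta_0)\in S$. For small $\vp$, the new map thus takes the
value $\phi(\zeta_0)$ at $(\Theta(\zeta_0)-\vp)/(1-2\vp)$. Letting $\vp\to0$
gives $G(z)\le\re\Theta(\zeta_0)$. Letting $b$ increase to $1-|\phi|^2$ gives
(\ref{gain}).

\begin{lem}\label{lem3}
Each $z\in V$ has exactly one extremal map $\phi^z$, and the zero of
$\ell_z\circ\phi^z$ at $G(z)$ is simple.
\end{lem}

\begin{proof}
Put $\theta=G(z)$. Let $\phi_0,\phi_1$ be extremal, and choose admissible maps
$\phi_{0,k}\to\phi_0$ and $\phi_{1,k}\to\phi_1$. Let
$\psi_k=\phi_{1,k}-\phi_{0,k}$, let $m_k$ be the function $h_{1/2}$ of
Lemma~\ref{lem1} for this pair, and put $\gamma_k=\phi_{0,k}+m_k\psi_k$. By
(Sch), $m_k(\theta)$ is bounded, so $\ell_z(\gamma_k(\theta))\to0$. After
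passing to a subsequence, Hurwitz's theorem gives zeros $\zeta_k\to\theta$ of
$\ell_z\circ\gamma_k$. By (\ref{gain}), $p_{\gamma_k}(\zeta_k)\to0$.

Again by (Sch), there is a fixed segment $I_0\subset I$ around $0$ on which
$1/4\le m_k\le3/4$. On $I_0$,
\[
1-|\gamma_k|^2\ge m_k(1-m_k)|\psi_k|^2\ge\tfrac3{16}|\psi_k|^2.
\]
Hence $\psi_k\to0$ in $L^2(I_0)$. The subharmonic functions $\log|\psi_k|$ are
uniformly bounded above for $\re\zeta\le1/2$, and their integrals over $I_0$
tend to $-\infty$. So they tend to $-\infty$ for $0<\re\zeta<1/2$, and
$\phi_0=\phi_1$.

Suppose next that $f=\ell_z\circ\phi^z$ vanishes to order $m\ge2$ at $\theta$.
For each $\phi\in\mathcal F$, the function $\ell_z\circ\phi$ has a logarithm on
$\{0<\re\zeta<\theta\}$ that is the principal one near $L$. This logarithm
depends continuously on $\phi$ and commutes with vertical translations. Put
$\zeta_\pm=\theta-\vp e^{\pm i\alpha}$, where $0<\alpha<\pi/m$. As
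$\alpha<\pi/2$, the common real part $\theta'$ of these points is less than
$\theta$. Moreover, $\log f(\zeta_+)-\log f(\zeta_-)\to2im\alpha$ as
$\vp\to0$. We can therefore make this difference as close to $2\pi i$ as we
wish, with $\theta'\ge\theta/2$. This remains true when $\phi^z$ is replaced by
a nearby admissible map $\phi$; we do so, and keep the notation $f$.

Apply Lemma~\ref{lem1} to the vertical translates of $\phi$ whose values at
$\theta'$ are $\phi(\zeta_-)$ and $\phi(\zeta_+)$. Along the resulting path of
admissible maps, the value of $\ell_z$ at the image of $\theta'$ is
\[
f(\zeta_-)\Big(1+h_t(\theta')\Big(\frac{f(\zeta_+)}{f(\zeta_-)}-1\Big)\Big).
\]
By (Sch), $h_t(\theta')$ has a bound depending only on $\theta$, while
$f(\zeta_+)/f(\zeta_-)$ is as close to $1$ as we wish. So the second factor
stays in the right half-plane, and the argument changes by less than $\pi/2$
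along the path. But the change is close to $2\pi$, a contradiction.
\end{proof}

By uniqueness and compactness, $\phi^z$ depends continuously on $z\in V$. Fix
$z_*\in V$, put $\theta=G(z_*)$, and let $c$ be as in Lemma~\ref{lem2}. Choose
a closed disc $N\subset S$ about $\theta$, of radius less than $c$, in which
$\ell_{z_*}\circ\phi^{z_*}$ has no other zero. If $y$ is near $z_*$ and
$\phi:S\to\C^n$ is a holomorphic map near $\phi^{z_*}$, then $\ell_y\circ\phi$
has exactly one zero $F[\phi](y)$ in $N$. The function $F[\phi]$ is holomorphic
on a fixed neighborhood of $z_*$ and depends continuously on $\phi$. Write
$F_z=F[\phi^z]$. By (\ref{G}),
\begin{equation}\label{support}
G\le\re F_z,\qquad G(z)=F_z(z).
\end{equation}
For $z,z'$ near $z_*$, it follows that
\[
\re\big(F_{z'}(z')-F_{z'}(z)\big)\le G(z')-G(z)\le\re\big(F_z(z')-F_z(z)\big).
\]
Hence $G$ is $C^1$, and $\xi(z)$ is the complex gradient of $F_z$ at $z$.
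Differentiating the identity $y\cdot\phi^z(F_z(y))=1$ gives
\[
\xi(z)=-\frac{\phi^z(G(z))}{z\cdot(\phi^z)'(G(z))}\ne0.
\]
This proves (ii). Let $B_z$ be the second complex derivative of $F_z$ at $z$.
Near $z$, the function $F_z$ is constant on the hyperplane
$\{y:y\cdot\phi^z(G(z))=1\}$. So $B_z(v,v)=0$ when $\xi(z)\cdot v=0$.

Now set
\[
P(z,z')=F_{z'}(z)-F_z(z)+F_z(z')-F_{z'}(z').
\]
Taylor's formula gives, uniformly for $z$ near $z_*$ and $|v|=1$,
\[
\frac{P(z,z+tv)}{t^2}=\frac{\xi(z)-\xi(z+tv)}t\cdot v+B_z(v,v)+o(1).
\]
Thus (iii) follows, by a finite covering, once we show that
\begin{equation}\label{sector}
|P(z,z')|\le\frac2c\Big(1+\frac1c\Big)\re P(z,z')
\end{equation}
for $z,z'$ close to $z_*$.

Put $\phi_0=\phi^z$ and $\phi_1(\zeta)=\phi^{z'}(\zeta-i\beta)$, with $\beta$
real and small, so that $F[\phi_1]=F_{z'}+i\beta$. Let
\[
a=F[\phi_1](z)-F[\phi_0](z),\qquad a'=F[\phi_0](z')-F[\phi_1](z').
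\]
Then $P=a+a'$, and $\re a\ge0$, $\re a'\ge0$ by (\ref{support}). Choose $\beta$
so that $\im a=\im a'$. As $z,z'\to z_*$, we have $\beta\to0$, and both
$\phi_0$ and $\phi_1$ tend to $\phi^{z_*}$. Below, $o(1)$ refers to this limit.

Take $\lambda_0$ from Lemma~\ref{lem2}, let $|\lambda-\lambda_0|<c$, and put
$\phi_\lambda=(1-\lambda)\phi_0+\lambda\phi_1$. These $\lambda$ are bounded
independently of $z,z'$, so $F[\phi_\lambda]$ is defined. The lemma says that
\begin{equation}\label{compete}
\re F[\phi_\lambda](y)\ge G(y),\qquad y\in\{z,z'\}.
\end{equation}
For $j=0,1$, write
$\ell_y(\phi_j(\zeta))=(\zeta-F[\phi_j](y))g_j(\zeta)$. Both $g_0$ and $g_1$
tend uniformly on $N$ to the same zero-free function. So the value $q$ of
$g_1/g_0$ at $F[\phi_\lambda](y)$ is $1+o(1)$. The equation that defines
$F[\phi_\lambda](y)$ becomes
\[
F[\phi_\lambda](y)-F[\phi_0](y)
=\frac{\lambda q}{1-\lambda+\lambda q}\big(F[\phi_1](y)-F[\phi_0](y)\big).
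\]
Since $G(z)=\re F[\phi_0](z)$ and $G(z')=\re F[\phi_1](z')$, the two cases of
(\ref{compete}) read
\[
\re\big((\lambda+o(1))a\big)\ge0,\qquad
\re\big((1-\lambda+o(1))a'\big)\ge0,
\]
uniformly in $\lambda$. We choose $\lambda$ in the disc separately for each
inequality. For $z,z'$ close enough to $z_*$, this gives
\[
\re(\lambda_0a)\ge\frac c2|a|,\qquad
\re\big((1-\lambda_0)a'\big)\ge\frac c2|a'|.
\]
In the sum of these, the terms with $\im\lambda_0$ cancel, because
$\im a=\im a'$. Therefore
\[
\frac c2|P|\le(\re\lambda_0)\re a+(1-\re\lambda_0)\re a'
\le\Big(1+\frac1c\Big)\re P.
\]
This is (\ref{sector}). Proposition~\ref{prop1}, and with it
Theorem~\ref{thm1}, is proved.

\begin{rem}\label{rem4}
Definition (\ref{G}) is modeled on Poletsky's disc formula for the relative
extremal function ([\ref{P}]) and on complex interpolation. If $\Omega$ is the
unit ball of a norm, then $\{G\ge\theta\}$ is the closed dual ball of an
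interpolation space between the Euclidean norm and that norm. The uniqueness in
Lemma~\ref{lem3} then reflects the uniform convexity of such spaces
([\ref{CR}]). For a polydisc one obtains $\ell^q$-balls with $q=2/(1+\theta)$,
so $G$ need not be $C^2$, and the smoothing in section~2 cannot be omitted.
Inequality (\ref{sector}) is analogous to the $\delta$-monotonicity of
gradients of convex functions studied in [\ref{KM}].
\end{rem}
\medskip

\goodbreak
\centerline{5. LEMPERT'S THEOREM}

Lempert's result is the following ([\ref{L2}]; see [\ref{KW}] for a detailed
proof). Let $D$ be strongly $\C$-convex with real analytic boundary, and let
$a,b\in D$ be distinct. Then there are holomorphic maps $\varphi:\Delta\to D$
and $f:D\to\Delta$ with
\begin{equation}\label{retract}
f\circ\varphi=\mathrm{id}_\Delta,\qquad\varphi(0)=a,\qquad\varphi(f(b))=b.
\end{equation}
The same holds with the last condition replaced by
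$(f'(a)X)\,\varphi'(0)=X$, for a given vector $X\ne0$. Theorem~\ref{thm1}
removes all hypotheses on the boundary.

\begin{thm}\label{thm2}
Let $\Omega$ be any $\C$-convex domain in $\C^n$. Then the Carath\'eodory
pseudodistance, the Kobayashi pseudodistance, and the Lempert function of
$\Omega$ coincide, and so do the Carath\'eodory-Reiffen and Kobayashi-Royden
pseudometrics. If $\Omega$ contains no complex line, then through any two
points, and through any point in any direction, there is an analytic disc that
is a holomorphic retract of $\Omega$.
\end{thm}

To prove this, let $0\in\Omega$, and assume first that $\Omega$ contains no
complex line. The case $n=1$ is the Riemann mapping theorem. For $n\ge2$, take
maps $\varphi_j,f_j$ as in (\ref{retract}) for the domains $D_j$ of
Theorem~\ref{thm1}, with $j$ large. Since $f_j(a)=0$, a subsequence of the
$f_j$ converges to a map $f:\Omega\to\Delta$. For $0\ne z\in\Omega^*$, the
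functions $z\cdot\varphi_j$ have a fixed value at $0$, and map into
$z\cdot\Omega$, which is conformally a disc. So they are locally uniformly
bounded, and their limits also map into $z\cdot\Omega$. As $\Omega^*$ spans
$\C^n$, a subsequence of the $\varphi_j$ converges to a map
$\varphi:\Delta\to\Omega^{**}=\Omega$. The identities (\ref{retract}), and
their infinitesimal version, pass to the limit. Thus the Poincar\'e distance
from $0$ to $f(b)$ is an upper bound for the Lempert function and a lower bound
for the Carath\'eodory distance of $a$ and $b$. The metrics are treated in the
same way.

In general, $\Omega=\Omega^{**}$ is invariant under translation by the
annihilator of $\Omega^*$. So it is linearly equivalent to
$\Omega'\times\C^k$, where $\Omega'$ is a point or a $\C$-convex domain whose
dual complement spans. By (a) and Liouville's theorem, $\Omega'$ contains no
complex line. All the invariants in question are pulled back from $\Omega'$,
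and Theorem~\ref{thm2} follows.

\begin{rem}\label{rem5}
The pluricomplex Green function lies between $\log\tanh$ of the Carath\'eodory
distance and $\log\tanh$ of the Lempert function ([\ref{JP}]). On a $\C$-convex
domain it therefore equals both. In particular, it is symmetric in the pole and
the variable.
\end{rem}
\bigskip

\goodbreak
\centerline{REFERENCES}

\begin{enumerate}
\item\label{A}
Lars V.\ Ahlfors: \ Quasiconformal reflections, Acta Math. {\bf 109} (1963),
291--301.

\item\label{APS}
Mats Andersson, Mikael Passare, and Ragnar Sigurdsson: \ Complex Convexity and
Analytic Functionals, Progress in Math. {\bf 225}, Birkh\"auser, 2004.

\item\label{Ba}
David E.\ Barrett: \ Holomorphic projection and duality for domains in complex
projective space, Trans.\ Amer.\ Math.\ Soc. {\bf 368} (2016), 827--850.

\item\label{CR}
Michael Cwikel and Shlomo Reisner: \ Interpolation of uniformly convex Banach
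spaces, Proc.\ Amer.\ Math.\ Soc. {\bf 84} (1982), 555--559.

\item\label{E}
Armen Edigarian: \ A note on Costara's paper, Ann.\ Polon.\ Math. {\bf 83}
(2004), 189--191.

\item\label{EKZ}
Armen Edigarian, \L ukasz Kosi\'nski, and W\l odzimierz Zwonek: \ The Lempert
theorem and the tetrablock, J.\ Geom.\ Anal. {\bf 23} (2013), 1818--1831.

\item\label{F}
Franc Forstneri\v c: \ Polynomial hulls of sets fibered over the circle,
Indiana Univ.\ Math.\ J. {\bf 37} (1988), 869--889.

\item\label{H}
Lars H\"ormander: \ Notions of Convexity, Progress in Math. {\bf 127},
Birkh\"auser, 1994.

\item\label{J}
David Jacquet: \ $\C$-convex domains with $C^2$ boundary, Complex Var.\
Elliptic Equ. {\bf 51} (2006), 303--312.

\item\label{JP}
Marek Jarnicki and Peter Pflug: \ Invariant Distances and Metrics in Complex
Analysis, second edition, de Gruyter, 2013.

\item\label{KW}
\L ukasz Kosi\'nski and Tomasz Warszawski: \ Lempert theorem for strongly
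linearly convex domains, Ann.\ Polon.\ Math. {\bf 107} (2013), 167--216.

\item\label{KM}
Leonid V.\ Kovalev and Diego Maldonado: \ Mappings with convex potentials and
the quasiconformal Jacobian problem, Illinois J.\ Math. {\bf 49} (2005),
1039--1060.

\item\label{L1}
L\'aszl\'o Lempert: \ La m\'etrique de Kobayashi et la repr\'esentation des
domaines sur la boule, Bull.\ Soc.\ Math.\ France {\bf 109} (1981), 427--474;
Holomorphic retracts and intrinsic metrics in convex domains, Anal.\ Math.
{\bf 8} (1982), 257--261.

\item\label{L2}
L\'aszl\'o Lempert: \ Intrinsic distances and holomorphic retracts, Complex
Analysis and Applications '81 (Varna, 1981), 341--364, Bulgarian Acad.\ Sci.,
Sofia, 1984.

\item\label{NPZ}
Nikolai Nikolov, Peter Pflug, and W\l odzimierz Zwonek: \ An example of a
bounded $\C$-convex domain which is not biholomorphic to a convex domain,
Math.\ Scand. {\bf 102} (2008), 149--155.

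\item\label{PZ}
Peter Pflug and W\l odzimierz Zwonek: \ Exhausting domains of the symmetrized
bidisc, Ark.\ Mat. {\bf 50} (2012), 397--402.

\item\label{P}
Evgeny A.\ Poletsky: \ Plurisubharmonic functions as solutions of variational
problems, Proc.\ Symp.\ Pure Math. {\bf 52}, part~1, 163--171, Amer.\ Math.\
Soc., 1991.

\item\label{Sh}
Alexander I.\ Shnirelman: \ The degree of a quasi-ruled mapping and a nonlinear
Hilbert problem, Mat.\ Sb. {\bf 89} (1972), 366--389.

\item\label{Sl}
Zbigniew S\l odkowski: \ Polynomial hulls in $\C^2$ and quasicircles, Ann.\
Scuola Norm.\ Sup.\ Pisa Cl.\ Sci.\ (4) {\bf 16} (1989), 367--391.

\item\label{St}
Emil J.\ Straube: \ Good Stein neighborhood bases and regularity of the
$\bar\partial$-Neumann problem, Illinois J.\ Math. {\bf 45} (2001), 865--871.

\item\label{We}
Elias Wegert: \ Nonlinear Boundary Value Problems for Holomorphic Functions and
Singular Integral Equations, Akademie Verlag, 1992.

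\item\label{W}
Barnet M.\ Weinstock: \ Some conditions for uniform $H$-convexity, Illinois
J.\ Math. {\bf 19} (1975), 400--404.

\item\label{Wh}
Marshall A.\ Whittlesey: \ Polynomial hulls and $H^\infty$ control for a
hypoconvex constraint, Math.\ Ann. {\bf 317} (2000), 677--701.

\item\label{Z}
Sergei V.\ Znamenskii: \ Seven $\C$-convexity problems (in Russian), Complex
Analysis in Modern Mathematics, E.M.\ Chirka, editor, 123--131, FAZIS, Moscow,
2001.
\end{enumerate}

\end{document}
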